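\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\def\Q{{\mathbb Q}}
\def\Qb{\overline{\mathbb Q}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\bH{{\mathbb H}}
\def\bM{{\mathbb M}}
\def\bN{{\mathbb N}}
\def\cO{{\mathcal O}}
\def\cS{{\mathcal S}}
\def\cH{{\mathcal H}}
\def\cE{{\mathcal E}}
\def\cM{{\mathcal M}}
\def\cW{{\mathcal W}}
\def\cL{{\mathcal L}}
\def\cG{{\mathcal G}}
\def\p{{\mathfrak p}}
\def\ov{\overline}
\def\wh{\widehat}

\begin{document}

\title{Arithmetic flows and algebraic complete integrability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Buium and Previato attached to the Euler top a $p$-derivation that is linearized mod $p$ on the level sets. We construct such arithmetic flows, to any $p$-adic precision, for algebraically completely integrable systems with any number of degrees of freedom. We also prove a converse, in the form of a reciprocity law. A non-degenerate Liouville integrable system over $\Qb$ has arithmetic flows either in finitely many characteristics or, up to finitely many, precisely at the degree one primes of a number field. The system is algebraically completely integrable exactly when the second case holds and this field is $\Q$.
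\end{abstract}

\maketitle

\section{Introduction}

In Buium's arithmetic differential equations \cite{char} the role of a vector field is played by a $p$-derivation $\delta f=(\phi(f)-f^p)/p$, where $\phi$ lifts Frobenius. Buium and Previato \cite{BP} brought the Euler top into this theory, and expected that algebraically completely integrable (a.c.i.) systems of higher dimension would follow. Later work treated elliptic curves \cite{BP2,Hasse} and linear algebraic groups \cite{linear}; see also the survey \cite{Ham}. In \cite{Hasse} the linearization is lifted mod $p^2$ for certain elliptic curves, and its existence mod $p$ is conjectured for ordinary abelian schemes. In this paper we ask which integrable systems have an arithmetic analogue, and at which primes.

Consider an algebraic system over $\Qb$ with prime integrals $H_1,\dots,H_r$, whose level sets have dimension $n$ and carry $n$ independent commuting vector fields. Let $\omega$ be the column of dual $1$-forms on the level sets. The system is a.c.i.\ if these forms come from abelian varieties of dimension $n$, which we call its tori. An \emph{arithmetic flow of order $m$} at a prime $\p\mid p$ of $\Qb$ is a $p$-derivation on the $p$-adic completion of an open set of the phase space such that
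$$\delta H_1=\dots=\delta H_r=0,\qquad \frac{\phi^*}{p}\omega\equiv\Lambda\,\omega\mod p^m,$$
where the matrix $\Lambda$ is constant on the level sets. The flows of \cite{BP} have $n=m=1$. We first prove:

\begin{thm}\label{intro1}
An a.c.i.\ system has arithmetic flows of every order at almost all primes where its generic torus is ordinary. If it is Hamiltonian, and its tori have no isotrivial factor along a general symplectic leaf, then it has such flows at almost all primes.
\end{thm}

This covers, for instance, the Kovalevskaya top and the Neumann system in every dimension. The construction also proves the conjecture of \cite{Hasse}.

Our main result concerns Liouville integrable systems that are not assumed to be a.c.i. We impose a non-degeneracy condition on the monodromy of the periods (Definition \ref{nondeg}). It holds for the Hamiltonian systems in Theorem \ref{intro1}. It also holds whenever no non-zero period is fixed by all the unipotent monodromies along a leaf, such as those around separatrices.

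\begin{thm}\label{intro2}
For a non-degenerate integrable Hamiltonian system one of the following holds:

1) Arithmetic flows exist in only finitely many residue characteristics.

2) There is a number field $L\subset\Qb$ such that, for almost all $\p$, an arithmetic flow exists at $\p$ if and only if $L_\p=\Q_p$. At these primes there are flows of every order.

The system is a.c.i.\ if and only if 2 holds with $L=\Q$.
\end{thm}

So, among non-degenerate systems, having an arithmetic analogue at almost all primes characterizes algebraic complete integrability. For a system over $\Q$ the primes with a flow have density $0$ or $1/[L:\Q]$. Fields other than $\Q$ do occur. A particle in the Chebyshev potential of degree $d$ has arithmetic flows exactly for $p\equiv\pm1$ mod $d$, and here $L=\Q(\cos\frac{2\pi}{d})$. The precise statements are Theorems \ref{existence} and \ref{reciprocity}.

The closest earlier result in the converse direction is Bost's theorem that a Lie subalgebra which is $p$-closed for almost all primes is algebraic \cite{Bost}. We deduce from it a converse without any non-degeneracy hypothesis (Theorem \ref{general}). Bost's theorem, Tang's refinement \cite{Tang}, and Liu's results on foliations defined by closed forms \cite{Liu} need all or most primes. Theorem \ref{intro2} uses no transcendence method, and a \emph{single} large prime suffices to force its second case. The reason is that the Cartier operator is horizontal for the Gauss--Manin connection, a fact going back to Igusa, Manin and Katz \cite{Katz}. To produce flows we also use the cubic symmetry of Donagi and Markman \cite{DM}, which restricts the monodromy. For compact Lagrangian fibrations Varvak \cite{Varvak} has obtained such restrictions by a different method.

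Section 2 defines the systems and section 3 studies their periods. Section 4 recalls the arithmetic notions, and section 5 relates flows to the Hasse--Witt matrix. The results are stated, with examples, in section 6 and proved in section 7.

\section{Basic geometric setting}

We fix an embedding $\Qb\subset\C$.

\begin{definition}
An \emph{integrable system} $\cS$ consists of:

1) a smooth surjective morphism $\pi:X\to B$ of smooth irreducible affine $\Qb$-varieties, with geometrically irreducible fibers $X_b$ of dimension $n\geq1$;

2) \'etale coordinates $H_1,\dots,H_r$ on $B$, the \emph{prime integrals};

3) commuting vector fields $v_1,\dots,v_n$ that form a basis of $T_{X/B}$.
\end{definition}

The dual basis $\omega_1,\dots,\omega_n$ of $\Omega^1_{X/B}$ consists of closed forms, the \emph{time forms}. Let $\cW$ be their $\cO_B$-span.

The system is \emph{Hamiltonian} if $r\ge n$ and there is a closed $2$-form
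$$\Omega=\sum_{i=1}^n dH_i\wedge\tilde\omega_i$$
on $X$, relative to the functions $H_{n+1},\dots,H_r$, with $\tilde\omega_i$ lifting $\omega_i$. This is Liouville integrability on a Poisson variety with Casimirs $H_{n+1},\dots,H_r$: the functions $H_1,\dots,H_n$ are in involution and the $v_i$ are their Hamiltonian fields. The connected components of the level sets of the Casimirs in $B$ are called \emph{leaves}. Let $\nabla$ be the Gauss--Manin connection on $H^1_{dR}(X/B)$ and let $\partial_i=\partial/\partial H_i$. The equation $d\Omega=0$ gives the symmetry of \cite{DM}:
\begin{equation}\label{cubic}
\nabla_{\partial_i}[\omega_j]=\nabla_{\partial_j}[\omega_i],\qquad 1\le i,j\le n.
\end{equation}

\begin{definition}
The system is \emph{a.c.i.} if the geometric generic fiber of $\pi$ maps to an abelian variety of dimension $n$ in such a way that the $\omega_i$ are the pull-backs of a basis of invariant forms. If this holds with a semi-abelian variety, the system is \emph{linearizable on semi-abelian varieties}.
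\end{definition}

Such a map is \'etale. In \cite{AMV} it is usually required to be an open immersion; we allow finite covers, as in the generalized form of the notion.

We shall freely shrink $B$ and replace it by a connected finite \'etale cover. Lemmas \ref{criterion} and \ref{orderone} will justify this for arithmetic flows. Thus we may assume that $\pi$ has a section, and that $X$ is the complement of a relative normal crossing divisor in a smooth projective $Y\to B$. The time forms are \emph{of the first kind} if they are regular on $Y$.

\section{Periods of the classical flows}

In this section $\cS$ is Hamiltonian. Shrink $B$ so that its map to the space of leaves is a topological fibration. Let $\Gamma=\pi_1(B(\C),b)$, and let $\Gamma_0$ be the normal subgroup coming from the leaf through $b$. The germs at $b$ of the period vectors
$$\Big(\int_\gamma\omega_1,\dots,\int_\gamma\omega_n\Big),\qquad\gamma\in H_1(X_b,\C),$$
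form a representation $P$ of $\Gamma$.

\begin{definition}\label{nondeg}
The system is \emph{non-degenerate} if no conjugate of $P$ under $\mathrm{Aut}(\C)$ contains a non-zero vector with bounded $\Gamma_0$-orbit.
\end{definition}

A unipotent operator fixes every vector whose orbit is bounded. So $\cS$ is non-degenerate if no non-zero vector of $P$ is fixed by all the elements of $\Gamma_0$ that act unipotently.

Assume for the rest of the section that the time forms are of the first kind. They are then pulled back from the Albanese scheme of $Y/B$. Pass to a cover on which the algebraic monodromy group is connected. Let $A$ be the smallest quotient of the Albanese scheme, up to isogeny, from which the time forms are pulled back. We use the following notation:

\begin{itemize}
\item $\cH=H^1_{dR}(A/B)$, with Hodge bundle $\cE$, so that $\cW\subset\cE\subset\cH$;
\item $\cM\subset\cH$ is the subbundle generated by the iterated derivatives of $\cW$;
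\item $\bH$ is the rational local system of $\cH$, and $\bM\subset\bH_\C$ is that of $\cM$;
\item $G$ is the Zariski closure of $\Gamma$ acting on $\bH_{\C,b}$;
\item $D$ is the $\Q$-algebra of operators on $\cH$ induced by $\mathrm{End}(A)\otimes\Q$.
\end{itemize}

A cycle has zero period vector exactly when it annihilates $\cM$. So $P$ is dual to $\bM_b$.

We recall four results of Deligne. The group $G$ is semisimple. The Hodge components of an invariant tensor are invariant. Endomorphisms of the variation $\bH$ come from $D$ \cite[4.2.9, 4.1.2, 4.4.3]{D2}. Finally $\bH_\C$ is a direct sum of irreducible complex subvariations \cite[1.13]{Dfin}. By the second result the Hodge circle acts on the algebra $\mathrm{End}_\Gamma(\bH_{\mathbb R})$, and it must fix the center. Hence the isotypic components of $\bH$ are subvariations. By the minimality of $A$, every constituent of $\bH_\C$ is then a Galois conjugate of a constituent of $\bM$.

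\begin{lemma}\label{higgs}
Let $\bigoplus\bN_\alpha\subset\bH_\C$ be a direct sum of irreducible complex subvariations whose $(1,0)$-part is $\cW$. Suppose that $\Gamma_0$ has unbounded image on $\bN_\alpha$. Then:

1) No $\bN_\beta$ with $\beta\ne\alpha$ is isomorphic to $\bN_\alpha$ or to its dual.

2) The image of $G$ on $\bN_{\alpha,b}$ is the special linear group or a symplectic group.
\end{lemma}

\begin{proof}
Identify $\cW$ with the tangent bundle of the leaves by $\omega_i\leftrightarrow\partial_i$. For $w\in\cW_b$ let $\theta_w$ be the Higgs field in the direction $w$. We view it as an endomorphism of $\bH_{\C,b}$ of type $(-1,1)$. It kills every invariant tensor, because the Hodge components of such a tensor are flat. Since $G$ is reductive, $\theta_w\in\mathrm{Lie}\,G$.

By \eqref{cubic} we have $\theta_w(w')=\theta_{w'}(w)$ for $w,w'\in\cW_b$. If $w\in\bN_{\alpha,b}$ and $w'\in\bN_{\beta,b}$ with $\beta\neq\alpha$, this vector lies in both summands, so it is zero.

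If all $\theta_w$ vanished on $\bN_\alpha$ everywhere, its Hodge metric would be flat along the leaves and $\Gamma_0$ would be bounded on it. So for some $b$ there is $w\in\cW_b\cap\bN_{\alpha,b}$ with $\theta_w\neq0$ on $\bN_{\alpha,b}$. This element of $\mathrm{Lie}\,G$ vanishes on the other summands, which proves 1.

Let $\mathfrak g$ be the image of $\mathrm{Lie}\,G$ on $N=\bN_{\alpha,b}$; it is semisimple and irreducible. The formula $c(x,y)=\theta_{x^{1,0}}(y)$ defines a non-zero symmetric bilinear map $N\times N\to N$ with $c(x,\cdot)\in\mathfrak g$ for all $x$. In other words $\mathfrak g$ has a non-zero first prolongation. By the classification of Cartan and Kobayashi--Nagano \cite{KN} (see also \cite{MS}), the only irreducible semisimple complex linear Lie algebras with this property are $\mathfrak{sl}(N)$ and $\mathfrak{sp}(N)$.
\end{proof}

\begin{corollary}\label{acinondeg}
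If $\cS$ is a.c.i.\ and its tori have no isotrivial isogeny factor along a general leaf, then $\cS$ is non-degenerate.
\end{corollary}

\begin{proof}
Restrict to a finite cover of a general leaf, so that $\Gamma_0=\Gamma$. We have $\cW=\cE$, and Lemma \ref{higgs} applies to a decomposition of $\bH_\C$. As $\bH$ is self-dual, an unbounded summand is self-dual and has multiplicity one.

Conversely, on a self-dual summand of multiplicity one the polarization is non-degenerate, so both Hodge types occur. The associated invariant Hermitian form is then indefinite. By Schur's lemma the summand is not unitary, hence it is unbounded.

Thus the set of bounded summands is described by a Galois invariant condition, and their sum is defined over $\Q$. It carries an invariant lattice, so it has finite monodromy. It therefore comes from an isotrivial factor, and is zero. Every conjugate of $P$ is a quotient of $\bH_\C^\vee\simeq\bH_\C$, and the corollary follows.
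\end{proof}

From now on in this section $\cS$ is non-degenerate.

\begin{lemma}\label{ideal}
The space $\bH_{\C,b}$ has no non-zero vector with bounded $\Gamma_0$-orbit, and $\mathrm{End}_\Gamma(\bH)=D$. The right ideal
$$J=\{u\in D\otimes\Qb;\ u\cH\subset\cM\}$$
satisfies $J\cH=\cM$.
\end{lemma}

\begin{proof}
The vectors with bounded $\Gamma_0$-orbit form a $\Gamma$-submodule. The dual of an irreducible constituent of it would be a conjugate of a constituent of $P$, on which $\Gamma_0$ is bounded. So this submodule is zero.

An invariant endomorphism of type $(1,-1)$ has as image a flat subbundle of $\cE$. Such a subbundle is unitary, hence zero. So $\mathrm{End}_\Gamma(\bH)$ has type $(0,0)$ and equals $D$. By semisimplicity $\bM$ is the image of an element of $D\otimes\C$. The conditions defining $J$ are linear over $\Qb$, which gives the last assertion.
\end{proof}

Let $L_0\subset\Qb$ be the field of definition of the subspace $J$. Choose an idempotent $e\in D\otimes L_0$ generating $J$. Then $\cM=e\cH$ and $\cW\subset\cM\cap\cE=e\cE$.

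\begin{definition}
A non-degenerate Hamiltonian system is \emph{of eigenform type} if its time forms are of the first kind and $\cW=\cM\cap\cE$.
\end{definition}

Assume this is the case. Write $e=\sum e_\alpha$ with primitive orthogonal idempotents $e_\alpha\in D\otimes\Qb$, and set
$$\bM_\alpha=e_\alpha\bH_\C,\qquad\cM_\alpha=e_\alpha\cH,\qquad\cW_\alpha=e_\alpha\cE,\qquad n_\alpha=\mathrm{rank}\,\cW_\alpha.$$
The $\bM_\alpha$ are irreducible subvariations, and Lemma \ref{higgs} applies to all of them. So they are pairwise non-isomorphic, and
\begin{equation}\label{commutative}
e(D\otimes\Qb)e=\bigoplus_\alpha\Qb\,e_\alpha.
\end{equation}
Put $e^{(s)}=\sum_{n_\alpha=s}e_\alpha$. The \emph{period field} $L$ is the number field generated over $L_0$ by the coordinates of the $e^{(s)}$ in a $\Q$-basis of $D$. Equivalently, it is the smallest field over which all the subspaces $\bigoplus_{n_\alpha=s}\bM_{\alpha,b}$ of $H^1(X_b,\C)$ are defined. When there is only one $\alpha$, it is the field of definition of the linear relations among the periods.

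\begin{lemma}\label{rational}
A non-degenerate Hamiltonian system is a.c.i.\ if and only if it is of eigenform type with $L=\Q$.
\end{lemma}

\begin{proof}
If $\cW=e\cE$ with $e\in D$, then $\cW$ is the bundle of invariant forms of a quotient of $A$. This quotient has dimension $n$, so $\cS$ is a.c.i.

Conversely let $\cS$ be a.c.i., so that $\cW=\cE$. The orthogonal of $\cM$ for the polarization is a flat subbundle of $\cE$, hence zero by Lemma \ref{ideal}. So $\cM=\cH$ and $e=1$. By Lemma \ref{higgs} the polarization is non-degenerate on each $\bM_\alpha$, so $n_\alpha=\frac12\mathrm{rank}\,\bM_\alpha$. This number is invariant under Galois conjugation. Thus the $e^{(s)}$ are rational.
\end{proof}

\begin{lemma}\label{transversal}
Let $\cS$ be of eigenform type. Let $\cL_\alpha\subset\bigwedge^{n_\alpha}\cM_\alpha$ be generated by the iterated derivatives of $\det\cW_\alpha$. For every $b\in B(\C)$ and every linear surjection $q:\cM_{\alpha,b}\to\C^{n_\alpha}$, the form $\bigwedge^{n_\alpha}q$ does not vanish on $\cL_{\alpha,b}$.
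\end{lemma}

\begin{proof}
The space $\cL_{\alpha,b}$ is $G$-stable, so it is enough to find $g\in G$ with $g\cW_{\alpha,b}\cap\ker q=0$. Choose two opposite Borel subgroups. By Borel's fixed point theorem, the orbit closure of $\cW_{\alpha,b}$ in its Grassmannian contains a subspace fixed by the first. The orbit closure of $\ker q$ contains one fixed by the second.

In the standard representation of $SL$ or $Sp$, a Borel subgroup fixes just one subspace of each dimension. Those of complementary dimensions for opposite Borel subgroups are transversal. We conclude by Lemma \ref{higgs}, since transversality is an open condition.
\end{proof}

\section{Review of the arithmetic setting}

A \emph{prime} is a maximal ideal $\p$ of the ring of algebraic integers. Its residue field $\F$ is an algebraic closure of $\F_p$. ``Almost all $\p$'' means outside finitely many residue characteristics.

The finitely many objects attached to $\cS$ have models over $\cO_k[1/N]$, for a number field $k$ and an even integer $N$ divisible by its discriminant. Enlarging $N$ preserves in reduction any finite list of properties such as smoothness, irreducibility of fibers, ranks, linear independence, or emptiness of a scheme of finite type. A prime $\p\nmid N$ defines a map from $\cO_k[1/N]$ to the Witt ring $R=W(\F)$. We keep the same letters for the objects over $R$. A bar denotes reduction mod $p$ and a hat denotes $p$-adic completion.

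A \emph{Frobenius lift} on a flat $R$-algebra is a ring endomorphism $\phi$, compatible with the Frobenius of $R$, such that $\phi(f)\equiv f^p$ mod $p$. Its \emph{$p$-derivation} is $\delta f=(\phi(f)-f^p)/p$. Below $S\subset B$ is an affine open set over $R$ with $\ov S\ne\emptyset$. As the $H_i$ are \'etale coordinates, $\wh S$ has a unique Frobenius lift $\phi_S$ with $\delta H_i=0$.

\begin{definition}
Let $U\subset\pi^{-1}(S)$ be an affine open set with $\ov U\neq\emptyset$. An \emph{arithmetic flow of order $m$} on $\wh U$ is a $p$-derivation on $\cO(\wh U)$ such that:

1) $\delta H_1=\dots=\delta H_r=0$, that is, $\phi$ covers $\phi_S$;

2) for some $n\times n$ matrix $\Lambda$ over $\cO(\wh S)$ we have
$$\frac{\phi^*}{p}\omega\equiv\Lambda\,\omega\mod p^m\qquad\text{in }\Omega^1_{\wh U/\wh S}.$$
We say that $\cS$ has a flow \emph{at $\p$} if it has one on some such $\wh U$. If no order is mentioned, the order is one.
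\end{definition}

On the level sets $H=c$ with $\delta c=0$, condition 2 becomes the linearization condition of \cite{BP}.

\begin{lemma}\label{translate}
Let $\phi$ be a Frobenius lift on $\wh U$ covering $\phi_S$, and let $z\in\cO(\wh U)^n$. In multi-index notation, the formula
$$\phi_z(f)=\sum_I\frac{(pz)^I}{I!}\,\phi(v^If)$$
defines a Frobenius lift covering $\phi_S$, and $\phi_z^*\omega=\phi^*\omega+p\,dz$.
\end{lemma}

\begin{proof}
The series converges and is congruent to $\phi(f)$ mod $p$, because $p$ is odd. It defines a ring homomorphism by Leibniz's rule, since the $v_i$ commute. Differentiating it, and using $df=\sum(v_if)\omega_i$, we get
$$d\phi_z(f)=\sum_i\phi_z(v_if)\,(\phi^*\omega_i+p\,dz_i).$$
The left side also equals $\sum_i\phi_z(v_if)\,\phi_z^*\omega_i$. As the $df$ generate the $1$-forms, the lemma follows.
\end{proof}

\begin{lemma}\label{criterion}
Let $U=\pi^{-1}(S)$, and let $\phi_0$ be a Frobenius lift on $\wh U$ covering $\phi_S$; one exists by smoothness. Suppose that for all $i$
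\begin{equation}\label{crit}
\frac{\phi_0^*}{p}\omega_i\ \in\ \sum_j\cO(\wh S)\,\omega_j+d\,\cO(\wh U)+p^m\,\Omega^1_{\wh U/\wh S}.
\end{equation}
Then $\wh U$ carries a flow of order $m$. Moreover \eqref{crit} holds as soon as it holds after base change by a finite \'etale surjection $S'\to S$.
\end{lemma}

\begin{proof}
The exact terms are removed by Lemma \ref{translate}. For the last assertion apply an $\cO(\wh S)$-linear retraction $\cO(\wh{S'})\to\cO(\wh S)$, which commutes with the relative differential.
\end{proof}

\section{Hasse--Witt matrix}

We recall some facts from \cite{Katz,Oda}. A superscript $(p)$ denotes base change by the Frobenius of $\ov B$. For $Z$ smooth over $\ov B$, the Cartier operator $C$ sends closed relative $1$-forms on $Z$ to $1$-forms on $Z^{(p)}$. It is $\cO_{\ov B}$-linear, and on affine open sets its kernel consists of the exact forms. For every Frobenius lift $\phi$ covering $\phi_S$, the form $\phi^*\eta/p$ is closed mod $p$, and
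\begin{equation}\label{mazur}
C\Big(\frac{\phi^*}{p}\eta\Big)=\eta^{(p)}.
\end{equation}
This is seen at once for $\eta=g\,df$.

The operator $C$ induces a functorial map $V$ from $H^1_{dR}(Z/\ov B)$ to the $1$-forms on $Z^{(p)}$. This map is \emph{horizontal}, when the target is given the connection that kills all $\eta^{(p)}$. For an abelian scheme it is the Verschiebung $V:\ov\cH\to\ov\cE^{(p)}$, which is surjective. Its restriction to $\ov\cE$ is generically bijective exactly when the generic fiber is ordinary.

\begin{lemma}\label{orderone}
The system has an arithmetic flow at $\p$ if and only if
$$C\omega=h\,\omega^{(p)}\qquad\text{for some }h\in GL_n(\F(\ov B)).$$
In this case $\ov\Lambda=h^{-1}$.
\end{lemma}

\begin{proof}
Given a flow, \eqref{mazur} yields $\omega^{(p)}=\ov\Lambda\,C\omega$, so $\ov\Lambda$ is invertible. Conversely choose $S$ such that $h$ is regular and invertible on $\ov S$. Then $C$ kills $\phi_0^*\omega/p-h^{-1}\omega$, so \eqref{crit} holds with $m=1$.
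\end{proof}

We call $h$ the \emph{Hasse--Witt matrix} of the system. Its existence is insensitive to finite \'etale base change. By Cartier's formula it is equivalent to the relations $v_j^p=\sum_ih_{ij}v_i$.

\begin{lemma}\label{poles}
For almost all $\p$, the existence of a flow at $\p$ implies that the time forms have logarithmic poles on $Y$. If $\cS$ is Hamiltonian and non-degenerate, it implies that they are of the first kind.
\end{lemma}

\begin{proof}
The first step is standard; compare \cite{Liu}. Let $t=0$ be a local equation of a boundary component, and let $\mu$ be the largest order of pole of the $\omega_i$ along it. For almost all $\p$ this order is the same mod $\p$, and $\mu\le p$. Then $t^p\omega_i$ is regular, so $C\omega_i$ has at most a simple pole. As $\omega^{(p)}=h^{-1}C\omega$, we get $\mu\leq1$. A closed form with simple poles is logarithmic.

The residues along a component form, up to $2\pi\sqrt{-1}$, a period vector with finite $\Gamma$-orbit. In the non-degenerate case this vector is zero.
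\end{proof}

The next lemma is a variant of the unit root splitting of Dwork and Katz \cite{Dwork}.

\begin{lemma}\label{allorders}
Let $a:X\to A$ be a $B$-morphism to an abelian scheme, and let $e\in\mathrm{End}(A)\otimes{\mathbb Z}_p$ be an idempotent such that $a^*$ identifies $e\cE$ with $\cW$. Suppose that $V:\ov\cW\to\ov\cW^{(p)}$ is bijective over $\ov S$. Then \eqref{crit} holds for every $m$.
\end{lemma}

\begin{proof}
Work over $\wh S$ and write $\cM=e\cH$. The crystalline Frobenius $\Phi:\phi_S^*\cH\to\cH$ commutes with $e$. Mod $p$ it has kernel $\ov\cE^{(p)}$ and image $\ker V$. By hypothesis $\ov\cM=\ov\cW\oplus K$, where $K=\ov\cM\cap\ker V$. Therefore
$$\Phi(K^{(p)})=\Phi(\ov\cM^{(p)})=K.$$
So every iterate of $\Phi$ on $\cM$ has image $K$ mod $p$. By Nakayama's lemma
\begin{equation}\label{unitroot}
\cM=\cW+\Phi^m\big((\phi_S^m)^*\cM\big).
\end{equation}

Let $\rho:\cH\to H^1_{dR}(\wh U/\wh S)$ be the pull-back by $a$. It carries $\Phi$ to $\phi_0^*$. We claim that there is $\xi_i\in\cM$ with $\rho(\xi_i)=[\phi_0^*\omega_i/p]$. This needs an argument, since the target of $\rho$ has $p$-torsion.

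Let $Z$ be smooth over $\wh S$, and let $f$ be a map from $\ov Z$ to $\ov A^{(p)}$ with zero differential. Choose local lifts $f_\lambda$ with values in $\phi_S^*\wh A$. Let $\eta$ be an invariant form on $\phi_S^*\wh A$, with formal logarithm $\log_\eta$. The crystalline pull-back of $\eta$ is represented by the \v Cech--de Rham cocycle
$$\big(f_\lambda^*\eta,\ \log_\eta(f_\lambda-f_\mu)\big).$$
Both entries are divisible by $p$. Other lifts $f'_\lambda$ change the cocycle by the coboundary of the functions $\log_\eta(f'_\lambda-f_\lambda)$, which are also divisible by $p$. So the cocycle divided by $p$ has a well defined class, functorial in $Z$.

Take $Z=\wh A$, with $f$ the relative Frobenius and $\eta=\phi_S^*\omega_i$. We get a class $\xi_i$ with $p\xi_i=\Phi(\phi_S^*\omega_i)$, hence $\xi_i\in\cM$. On $\wh U$ the map $a\circ\phi_0$ supplies a global lift. So $\rho(\xi_i)=[\phi_0^*\omega_i/p]$, as claimed.

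Now decompose $\xi_i$ according to \eqref{unitroot}. The operator $(\phi_0^m)^*$ is divisible by $p^m$ on $1$-forms. So the image under $\rho$ of the second component is represented by a form divisible by $p^m$. This is \eqref{crit}.
\end{proof}

\section{Statement of the main results}

We begin with the precise form of Theorem \ref{intro1}.

\begin{thm}\label{existence}
Let $\cS$ be a.c.i., and let $A$ be the abelian scheme of its tori, over a cover of $B$.

1) For almost all $\p$, the system has an arithmetic flow at $\p$ if and only if the generic fiber of $\ov A$ is ordinary. In that case there is an $S$ such that the completion of $\pi^{-1}(S)$ carries flows of every order. Their matrices $\Lambda$ reduce to the inverse of the Hasse--Witt matrix.

2) If $\cS$ is Hamiltonian and its tori have no isotrivial isogeny factor along a general leaf, such flows exist for almost all $\p$.
\end{thm}

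\begin{remark}
The proofs of Lemmas \ref{criterion} and \ref{allorders} apply to any affine open set of an ordinary abelian scheme over the Witt ring of an algebraically closed field of odd characteristic. This gives the conjecture of \cite{Hasse}, modulo every power of $p$. We do not assert that the congruences can be replaced by an equality.
\end{remark}

\begin{remark}
The parameterization of flows in \cite{BP} extends as well. Let $\phi$ be a flow on $\wh U$. Every Frobenius lift covering $\phi_S$ is congruent mod $p^2$ to some $\phi_z$, with $z$ unique mod $p$. By Lemmas \ref{translate} and \ref{orderone}, $\phi_z$ is a flow if and only if $d\ov z=0$. So the flows on $\wh U$, taken mod $p$, form a principal homogeneous space for the $n$-tuples of functions on $\ov U$ killed by $v_1,\dots,v_n$.
\end{remark}

Next comes the reciprocity law.

\begin{thm}\label{reciprocity}
Let $\cS$ be a non-degenerate integrable Hamiltonian system. For almost all $\p$ the following are equivalent:

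1) $\cS$ has an arithmetic flow at $\p$.

2) For some $S$, the completion of $\pi^{-1}(S)$ carries flows of every order.

3) $\cS$ is of eigenform type, and its period field satisfies $L_\p=\Q_p$.
\end{thm}

Together with Lemma \ref{rational} this gives Theorem \ref{intro2}.

\begin{corollary}\label{density}
A non-degenerate integrable Hamiltonian system is a.c.i.\ if and only if it has arithmetic flows at almost all primes.

If it is defined over $\Q$, the set of rational primes with a flow is finite, or differs by a finite set from the set of primes that split completely in a Galois extension $L/\Q$. In particular, flows at a set of primes of upper density greater than $1/2$ force the system to be a.c.i.
\end{corollary}

For degenerate or non-Hamiltonian systems one implication survives.

\begin{thm}\label{general}
An integrable system with arithmetic flows at almost all primes is linearizable on semi-abelian varieties.
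\end{thm}

\begin{example}
Assertion 2 of Theorem \ref{existence} applies whenever the tori degenerate totally along a general leaf. For the Neumann system on the $n$-sphere the tori are isogenous to the Jacobians of
$$y^2=\prod_{i=0}^n(x-a_i)\prod_{j=1}^n(x-c_j),$$
where the $c_j$ are integrals \cite{AMV}. Letting $c_j\to a_j$ gives a rational curve with $n$ nodes.

For the Kovalevskaya top they are isogenous to the Jacobians of Kovalevskaya's curves, which in suitable units read
$$y^2=\big((x-E)^2-I\big)\big(x((x-E)^2+1-I)-\ell\big).$$
Here $E$ and $I$ are integrals and $\ell$ is a Casimir \cite{BRS}. For general $\ell$, take $I=0$ and let $E$ be a root of the discriminant of the cubic factor. This gives a rational curve with two nodes.

So both systems have flows of every order at almost all primes.
\end{example}

\begin{example}
Let $H=y^2-T(x)$, where $T$ has degree $d\ge3$ and non-degenerate critical points, and let $\omega=dx/y$. The monodromy is generated by unipotent Picard--Lefschetz transformations. An invariant period is an entire function of $H$ that tends to $0$ at infinity, so it vanishes. Hence the system is non-degenerate.

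If $d\ge5$ and the critical values are distinct, the monodromy is irreducible on the $H^1$ of the compactified level curves. Then $\cM\cap\cE$ has rank at least $2$, and flows exist in only finitely many characteristics.

Now let $T$ be the Chebyshev polynomial, so $T(u+u^{-1})=u^d+u^{-d}$, and let $p\nmid 2d$. Put $x=u+u^{-1}$ and $\eta_l=(u^l-u^{-l})\,du/uy$. Then
$$\omega=\eta_1=y^{-p}(u-u^{-1})(u^d+u^{-d}+H)^{\frac{p-1}{2}}\,\frac{du}{u}.$$
There is exactly one pair of integers $j,l$ with $|j|\le\frac{p-1}{2}$ and $1+dj=pl$, and it has $0<|l|<d/2$. Hence $C\omega=c(H)\,\eta_l^{(p)}$, where $c(H)$ is the coefficient of $u^{dj}$ in $(u^d+u^{-d}+H)^{(p-1)/2}$. This coefficient is non-zero mod $p$. By Lemma \ref{orderone} a flow exists if and only if $l=\pm1$, that is, $p\equiv\pm1$ mod $d$.

So $L=\Q(\cos\frac{2\pi}{d})$, and the system is a.c.i.\ exactly for $d=3,4,6$. The endomorphisms at work are the real multiplications of \cite{TTV}; see \cite{Takei} for related computations of the Cartier operator. By \cite{Moller}, every Teichm\"uller curve gives in the same way a system of eigenform type, with $L$ its trace field.
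\end{example}

\begin{remark}
Non-degeneracy cannot be dropped from Corollary \ref{density}. The system $H=y^2-x^4$ is a.c.i.\ and isotrivial, and it has flows only for $p\equiv1$ mod $4$.
\end{remark}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{reciprocity}]
Clearly 2 implies 1. By Lemma \ref{poles} we may assume that the time forms are of the first kind, since otherwise 1, 2 and 3 all fail for almost all $\p$. We use the notation of section 3.

Let $D_{\mathbb Z}\subset D$ be the order induced by $\mathrm{End}(A)$. Put $\ov D=D_{\mathbb Z}\otimes\F$, and let $\sigma$ be the automorphism of $\ov D$ given by the Frobenius of $\F$. We discard finitely many characteristics, so that the following hold:

\begin{itemize}
\item $\ov D$ acts faithfully on $\ov\cH$, and $\ov\cE$ injects into the forms on $\ov X$.
\item $\ov\cM=\ov e\,\ov\cH$ is generated by the iterated derivatives of $\ov\cW$.
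\item The subspace $\ov J=\ov e\,\ov D$ is $\sigma$-stable if and only if $(L_0)_\p=\Q_p$. This is possible because $L_0$ is generated by the entries of a reduced echelon basis of $J$.
\end{itemize}

If $\cS$ is of eigenform type we also arrange that:

\begin{itemize}
\item Equation \eqref{commutative} holds mod $\p$.
\item $L_\p=\Q_p$ if and only if $\sigma$ fixes $\ov J$ and all the $\ov e^{(s)}$.
\item $\ov\cL_\alpha$ is generated by the iterated derivatives of $\det\ov\cW_\alpha$, and Lemma \ref{transversal} holds at all geometric points of $\ov B$. This is possible because that lemma asserts the emptiness of a closed subscheme of a Grassmann bundle.
\end{itemize}

We work over the generic point of $\ov B$. The map $V$ is $\F$-linear and commutes with $D_{\mathbb Z}$. Since $(cu)^{(p)}=c^pu^{(p)}$ for $c\in\F$, we have $V\circ u=(\sigma^{-1}u)^{(p)}\circ V$ for all $u\in\ov D$. As $V$ maps onto $\ov\cE^{(p)}$, it follows that
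\begin{equation}\label{twist}
V(u\,\ov\cH)=\big((\sigma^{-1}u)\,\ov\cE\big)^{(p)}.
\end{equation}

\medskip

\emph{1 implies 3.} By Lemma \ref{orderone}, $V$ maps $\ov\cW$ bijectively onto $\ov\cW^{(p)}$. The latter space is stable under the connection, and $V$ is horizontal. So $V$ maps all the derivatives of $\ov\cW$ into it, and $V(\ov\cM)=\ov\cW^{(p)}$. Put $e'=\sigma^{-1}\ov e$. Comparing with \eqref{twist} we find
\begin{equation}\label{key}
\ov\cW=e'\,\ov\cE.
\end{equation}
In particular $\ov\cW$ lies in the $\nabla$-stable space $e'\,\ov\cH$. Therefore so does $\ov\cM=\ov e\,\ov\cH$. By faithfulness $e'\ov e=\ov e$, so $\ov J\subset\sigma^{-1}\ov J$. These two spaces have the same dimension, hence they coincide.

Thus $(L_0)_\p=\Q_p$, and $e'=\ov e$ because $e\in D\otimes L_0$. Now \eqref{key} shows that $e\cE$ has rank $n$. So $\cW=e\cE$, and $\cS$ is of eigenform type.

By \eqref{commutative}, $\sigma^{-1}$ permutes the $\ov e_\alpha$, say $\sigma^{-1}\ov e_\alpha=\ov e_{\alpha'}$. By \eqref{twist}, $V$ maps $\ov\cW_\alpha$ into $\ov\cW_{\alpha'}^{(p)}$. Since $V$ is bijective on $\ov\cW$, we get $n_\alpha=n_{\alpha'}$ for all $\alpha$. So $\sigma$ fixes the $\ov e^{(s)}$, and $L_\p=\Q_p$.

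\medskip

\emph{3 implies 2.} Now $\sigma$ fixes $\ov e$ and the $\ov e^{(s)}$. So again $\sigma^{-1}\ov e_\alpha=\ov e_{\alpha'}$, with $n_{\alpha'}=n_\alpha$. By \eqref{twist} we have a horizontal surjection
$$q:\ov\cM_\alpha\longrightarrow\ov\cW_{\alpha'}^{(p)}$$
onto a space of dimension $n_\alpha$.

If $q$ were not injective on $\ov\cW_\alpha$, the horizontal map $\bigwedge^{n_\alpha}q$ would kill $\det\ov\cW_\alpha$. It would then kill all of $\ov\cL_\alpha$, contrary to Lemma \ref{transversal} mod $\p$. So $V:\ov\cW\to\ov\cW^{(p)}$ is bijective at the generic point.

Choose an open set $S$ of the original base such that $V$ is bijective over the reduction of its preimage $S'$ in the cover of section 3. Since $L_\p=\Q_p$, the idempotent $e$ lies in $D_{\mathbb Z}\otimes{\mathbb Z}_p$. Lemma \ref{allorders} gives \eqref{crit} over $S'$ for every $m$, and Lemma \ref{criterion} gives flows of every order over $S$.
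\end{proof}

\begin{proof}[Proof of Theorem \ref{existence}]
Here $\cW=\cE$. By Lemma \ref{orderone} a flow exists exactly when $V$ is generically bijective on $\ov\cE$, that is, when $\ov A$ is generically ordinary. The rest of assertion 1 follows from Lemma \ref{allorders} with $e=1$, and from Lemmas \ref{criterion} and \ref{orderone}.

In the situation of assertion 2 the system is non-degenerate by Corollary \ref{acinondeg}. It is of eigenform type with $L=\Q$ by Lemma \ref{rational}. So Theorem \ref{reciprocity} applies at almost all primes.
\end{proof}

\begin{proof}[Proof of Corollary \ref{density}]
By Chebotarev's theorem, $\Q$ is the only number field in which almost all primes have degree one. With Theorem \ref{reciprocity} and Lemma \ref{rational} this gives the first assertion.

For a system over $\Q$, the existence of a flow at $\p$ depends only on $p$. So if $\cS$ is of eigenform type, almost every $p$ with one prime factor of degree one in $L$ splits completely in $L$. By Chebotarev's theorem again $L$ is Galois, and these primes have density $1/[L:\Q]$.
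\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
We use two results over number fields. First, a Lie subalgebra of the Lie algebra of an algebraic group is algebraic if it is closed under $p$-th powers modulo almost all primes \cite[Theorem 2.3]{Bost}. Second, a closed $1$-form on a smooth affine variety is exact if it is exact modulo almost all primes. The latter is the case of a unipotent connection of rank two in the solvable case of Grothendieck's conjecture \cite{Andre}, \cite[Theorem 2.9]{Bost}.

By Lemma \ref{poles} the time forms are logarithmic. After a base change they are therefore pulled back from invariant forms on the generalized Albanese scheme $\cG\to B$, which is an extension of an abelian scheme by a torus. Define $\cM\subset H^1_{dR}(\cG/B)$ and $\bM$ as in section 3.

For almost all $\p$ we have $C\omega=h\,\omega^{(p)}$. The matrix $h$ is regular on $\ov B$, because $C\omega$ is regular and the $\omega_j^{(p)}$ form a basis. By horizontality
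\begin{equation}\label{derivatives}
V(\nabla^I\omega)=(\partial^Ih)\,\omega^{(p)}
\end{equation}
for every multi-index $I$.

Fix $b\in B(\Qb)$. The Cartier operator is dual to the $p$-th power map, so the annihilator of $\cW_b$ in $\mathrm{Lie}\,\cG_b$ is $p$-closed for almost all $\p$. It is therefore the Lie algebra of a connected subgroup $\cG'_b$.

By \eqref{derivatives}, the restriction to $\cG'_b$ of any class in $\cM_b$ is killed by $V$ for almost all $\p$. On a dense affine open set of $\cG'_b$ this restriction is represented by a closed form that is exact modulo almost all primes, hence exact. So the restriction is zero, and
$$\cW_b\subset\cM_b\subset H^1_{dR}(\cG_b/\cG'_b).$$
Over $\C$ the last space is spanned by $\cW_b$ and its complex conjugate. Let $\bN$ be the smallest rational local subsystem containing $\bM$. We have shown that $\bN_b=H^1(\cG_b/\cG'_b,\Q)$.

Thus $\bN_b$ is a mixed Hodge substructure for all algebraic $b$. This is a closed condition on $b\in B(\C)$, because Deligne's bigrading varies continuously. So it holds for all $b\in B(\C)$. The Hodge numbers of $\bN_b$ are determined by its weight filtration, hence are constant.

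By \cite[10.1.3]{D3}, $\bN_b$ is then the $H^1$ of a quotient of $\cG_b$ of dimension $n$, whose invariant forms are $\cW_b$. Take $b$ generic over $\Qb$. Since connected subgroups of a semi-abelian variety are defined over any algebraically closed field of definition, the theorem follows.
\end{proof}

\end{document}
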